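# On the Hasse principle for intersections of two quadrics in $\mathbb P^6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a number field and let $X\subset\mathbb P^6_k$ be a smooth complete intersection of two quadrics. We prove that $X$ has a rational point if it has a point in every completion of $k$. The corresponding statement in $\mathbb P^n$ was known for $n\ge 7$, and conditionally for $n=6$. The proof applies the approximation method for zero-cycles on Severi–Brauer fibrations to the even Clifford algebra of the pencil of quadrics containing $X$.

*Mathematics Subject Classification:* 14G12, 11D09, 11E12, 14F22.

## 0. Introduction

Let $k$ be a number field and let $X\subset\mathbb P^n_k$ be a smooth complete intersection of two quadrics. The Hasse principle can fail for $n=4$ [2], and it is conjectured to hold for all $n\ge5$. In 1987 Colliot-Thélène, Sansuc and Swinnerton-Dyer [6] proved it for $n\ge8$. In 2018 Heath-Brown [13] settled the case $n=7$, and Colliot-Thélène [5] later gave a second proof. Wittenberg [19] obtained all $n\ge5$ assuming Schinzel's hypothesis and the finiteness of Tate–Shafarevich groups of elliptic curves. Over $\mathbb Q$, the circle method has recently reached nine variables, that is, $n\ge 8$ [14]. To our knowledge, the unconditional results for $n=6$ require special features of $X$, such as a conic or a pair of conjugate lines.

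We settle the case $n=6$.

**Theorem 0.1.** *Let $k$ be a number field and let $X\subset\mathbb P^6_k$ be a smooth complete intersection of two quadrics. If $X(k_v)\neq\emptyset$ for every place $v$ of $k$, then $X(k)\neq\emptyset$.*

Together with the results just cited, this gives the following.

**Corollary 0.2.** *For every $n\ge6$, smooth complete intersections of two quadrics in $\mathbb P^n_k$ satisfy the Hasse principle and weak approximation.*

The case $n=5$ is not treated here. As in [5], we reduce to a theorem of Salberger on varieties which contain a conic. The conic is supplied by the next statement.

**Theorem 0.3.** *Under the hypotheses of Theorem 0.1, there is an extension $k'/k$ of odd degree such that some quadric in the pencil defining $X_{k'}$ contains a plane defined over $k'$.*

The even Clifford algebra of the pencil defines a Severi–Brauer fibration over $\mathbb P^1_k$, and Theorem 0.3 amounts to finding a point of odd degree on it. We use the method by which González-Avilés [10] studies zero-cycles on such fibrations. One considers functions on the base whose divisors lift to the fibration, specializes them at the degenerate fibres, and passes from local to global functions by an approximation lemma. That lemma originates with Salberger [17] and was extended by Colliot-Thélène [4] and Frossard [9]. The index of our fibration need not be squarefree, as it is in [10], so we prove the version we need directly (Lemma 2.4).

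The new ingredient is local. A point of $X(k_v)$ determines a double cover of $\mathbb P^1$ of genus one. A reciprocity law on this curve (Lemma 2.1) shows that the fibration has local zero-cycles of odd degree, and that they can be chosen to avoid every Brauer–Manin obstruction (Proposition 2.2). The use of curves of genus one and of Lichtenbaum's work in such local questions is due to Creutz and Viray [8] and to Colliot-Thélène [5]. The paper [8] also analyses the Brauer group of the analogous fibration for $n=4$.

## 1. Preliminaries

All fields have characteristic zero. We write $W(K)$ for the Witt ring of a field $K$ and $e_2\colon I^2K\to\operatorname{Br}K$ for the Clifford invariant; see [15] for the basic theory. The class of a quaternion algebra is denoted $(a,b)$. Every Brauer class below is killed by $2$, and local invariants are regarded as elements of $\mathbb F_2$.

Let $h\in K[s]$ be monic and separable of degree $d\ge0$. Put $K_h=K[s]/(h)$, and write $\operatorname{Tr}_h$, $N_h$ and $\operatorname{Cor}_h$ for the trace, norm and corestriction from $K_h$ to $K$. For $u\in K_h^*$, let $[u;h]\in W(K)$ be the class of the form
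$$z\longmapsto\operatorname{Tr}_h(uz^2/h').$$
It depends only on $u$ modulo squares. By Euler's formula, $\operatorname{Tr}_h(w/h')$ is the coefficient of $s^{d-1}$ in the representative of $w$ of degree less than $d$. The monomials $s^j$ with $2j\le d-2$ therefore span a totally isotropic subspace for $[1;h]$, and
$$[1;h]=0\quad(d\text{ even}),\qquad [1;h]=\langle1\rangle\quad(d\text{ odd}).\tag{1}$$
If $h_1$ and $h_2$ are coprime, the Chinese remainder theorem gives
$$[u;h_1h_2]=[uh_2;h_1]+[uh_1;h_2].\tag{2}$$

Now let $k$ be a number field and let $X\subset\mathbb P^6_k$ be a smooth complete intersection of two quadrics. Write its pencil as $q_t=tq_\infty-q_0$, with $q_\infty$ nondegenerate. The endomorphism expressing $q_0$ in terms of $q_\infty$ is self-adjoint. Its characteristic polynomial $f$ has degree $7$, and is separable because $X$ is smooth. The underlying vector space is thus free of rank one over $k_f$, and we obtain the classical normal form
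$$q_t(z)=\operatorname{Tr}_f\big(\varepsilon\,(t-s)\,z^2/f'\big),\qquad z\in k_f,\tag{3}$$
for some $\varepsilon\in k_f^*$. After multiplying both forms by $N_f(\varepsilon)$, we may assume that $N_f(\varepsilon)$ is a square.

**Lemma 1.1.** *Let $K$ be a completion of $k$ with $X(K)\ne\emptyset$. There is a separable polynomial $g\in K[s]$ of degree $4$, prime to $f$, such that $g/\varepsilon$ is a square in $K_f^*$.*

*Proof.* By (3) and Euler's formula, a nonzero vector $z$ defines a point of $X$ exactly when $\varepsilon z^2$ is represented by a polynomial $g$ of degree at most $4$. The morphism $X\to\mathbb P^4$, $z\mapsto g$, has finite fibres, so it is surjective. Since $X$ is smooth and geometrically connected, $X(K)$ is Zariski dense. A general point of $X(K)$ gives the required $g$. $\square$

For a monic divisor $h$ of $f$ in $k[s]$, put $h^*=f/h$ and
$$\beta_h=\operatorname{Cor}_h(\varepsilon,t-s)\in\operatorname{Br}k(t).$$
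Classes of this shape are studied in [7]. We call $h$ *special* if $N_h(\varepsilon)\in k^{*2}$. The divisors $1$ and $f$ are special, and $h^*$ is special whenever $h$ is.

Let $h$ be special, let $K\supset k$, and let $u\in K_h^*$. The forms $[\varepsilon u;h]$ and $[u;h]$ have the same dimension and determinant, so we may define
$$\delta_h(u)=e_2\big([\varepsilon u;h]-[u;h]\big).$$
The transfer of forms preserves $I^2$ and corresponds to corestriction under $e_2$ [1]. Applying this to $\langle 1/h'\rangle\otimes\langle1,-\varepsilon\rangle\otimes\langle1,-u\rangle$ gives
$$\delta_h(u)=\delta_h(1)+\operatorname{Cor}_h(\varepsilon,u).\tag{4}$$
Taking $K=k(t)$, we set
$$\alpha_h=\delta_h\big((t-s)h^*\big)=\beta_h+b_h,\qquad b_h=\delta_h(1)+\operatorname{Cor}_h(\varepsilon,h^*)\in\operatorname{Br}k.\tag{5}$$
We abbreviate $\alpha_f$ to $\alpha$. Note that $\alpha_1=0$.

Polynomials will be written in either of the variables $s$ and $t$. If $m\in K[t]$ is monic and separable and $\psi\in\operatorname{Br}K(t)$ is unramified at the zeros of $m$, we put
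$$\langle\psi,m\rangle=\sum_{P\mid m}\operatorname{Cor}_{K(P)/K}\,\psi(P)\in\operatorname{Br}K.$$
For a constant class $B$ this equals $(\deg m)B$.

**Lemma 1.2.** *Let $K\supset k$ be a field and let $h$ be a monic divisor of $f$ in $k[s]$.*

*(a) If $m\in K[t]$ is monic, separable and prime to $h$, then $\langle\beta_h,m\rangle=\operatorname{Cor}_h\big(\varepsilon,(-1)^{\deg m}m\big)$. The sign may be omitted if $h$ is special.*

*(b) If $h$ is special, then $\alpha_h+\alpha_{h^*}=\alpha$. The class $\alpha_h$ has residue $\varepsilon(P)$ at each zero $P$ of $h$, is unramified elsewhere on $\mathbb P^1_K$, and takes the value $b_h$ at infinity.*

*(c) Let $\tau\in K$ with $f(\tau)\ne0$. If $\alpha(\tau)=0$ and $q_\tau$ is isotropic over $K$, then $q_\tau$ vanishes on a subspace of dimension $3$.*

*Proof.* Part (a) is the projection formula. In (b), the first assertion follows from (2). The residues at finite points are read off from the definition of $\beta_h$. Since $N_h(\varepsilon)$ is a square, $\beta_h=\operatorname{Cor}_h(\varepsilon,1-s/t)$, and this class is unramified with value zero at infinity.

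For (c), formulas (1) and (2) give $[s-\tau;f]+[f;s-\tau]=0$. Hence $[\tau-s;f]=\langle f(\tau)\rangle$, and by (3) and (4)
$$\alpha(\tau)=\delta_f(\tau-s)=e_2\big(q_\tau-\langle f(\tau)\rangle\big).$$
As $q_\tau$ is isotropic, $q_\tau-\langle f(\tau)\rangle$ is represented by a form of dimension $6$. This form has trivial discriminant and trivial Clifford invariant, so it is hyperbolic. $\square$

In particular, $\alpha$ is the class of the even Clifford algebra of $q_t$.

**Definition.** Let $K\supset k$. A polynomial $m\in K[t]$ is *admissible* if it is monic, separable and prime to $f$, and $\alpha(P)=0$ at each of its zeros $P$.

The zeros of an admissible polynomial lift to the Severi–Brauer fibration attached to $\alpha$. These polynomials play the role of the divisorial norms of [10], and Lemma 1.2(a) describes their specialization at the degenerate fibres.

**Lemma 1.3.** *Let $K$ be a completion of $k$.*

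*(a) The admissible polynomials of a given degree form an open set, on which every $\langle\beta_h,\cdot\rangle$ is locally constant.*

*(b) If $m_1,m_2$ are admissible, there is an admissible $m$ of degree $\deg m_1+\deg m_2$ with $\langle\beta_h,m\rangle=\langle\beta_h,m_1\rangle+\langle\beta_h,m_2\rangle$ for all $h$.*

*(c) The degree of an admissible polynomial can be raised by $2$ without changing any of the values $\langle\beta_h,\cdot\rangle$.*

*Proof.* For a finite extension $K'/K$, the class of $\tau-s$ modulo squares in $(K'_f)^*$ is locally constant in $\tau\in K'$, away from the roots of $f$. Hence so is $\beta_h(\tau)$. Part (a) follows from this and Krasner's lemma. For (b), perturb $m_2$ so that it is prime to $m_1$, and multiply.

Part (c) is trivial for $K=\mathbb C$. Otherwise choose $\tau_0\in K$ with $f(\tau_0)\neq0$, and let $\tau$ be a generator of a quadratic extension of $K$ close to $\tau_0$. This extension splits $\alpha(\tau_0)$, so the minimal polynomial of $\tau$ is admissible. Its pairing with $\beta_h$ is $2\beta_h(\tau_0)=0$. Now apply (b). $\square$

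We shall use that corestriction is injective on the Brauer group of a local field. We also need three known theorems.

**(A)** (Lichtenbaum [16]; Witt [18] over $\mathbb R$.) Let $Y$ be a smooth, projective, geometrically connected curve over a $p$-adic field or over $\mathbb R$. An element of $\operatorname{Br}Y$ which pairs trivially with $\operatorname{Pic}Y$ is zero.

**(B)** (Salberger; see [11] and [5].) Over a number field, a smooth complete intersection of two quadrics in $\mathbb P^n$, $n\ge5$, which contains a conic satisfies the Hasse principle.

**(C)** (Amer and Brumer [3], combined with Springer's theorem.) If two quadratic forms over $k$ have a nontrivial common zero in an extension of odd degree, then they have one in $k$.

## 2. The proofs

The notation of Section 1 remains in force. We begin with the reciprocity law.

**Lemma 2.1.** *Let $K\supset k$ be a field and let $g\in K[t]$ have the properties stated in Lemma 1.1. Let $Y$ be the smooth projective curve $y^2=g(t)$. Let $h$ be special, let $B\in\operatorname{Br}K$ with $2B=0$, and put $\psi=\alpha_h+B$. Then the pullback of $\psi$ to $K(Y)$ lies in $\operatorname{Br}Y$. If this pullback is zero, then*
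$$\langle\psi,h^*\rangle=B.$$

*Proof.* The residue of $\psi$ at a zero $P$ of $h$ is the class of $g(P)$, which becomes a square on $Y$. This proves the first assertion.

Suppose that $\psi$ is split by $K(Y)=K(t)(\sqrt g)$. Then $\psi=(g,w)$ for some $w\in K(t)^*$, and we are free to multiply $w$ by norms from $K(Y)$. At a zero $P$ of $h$ where $g(P)$ is not a square, the valuation of $w$ is odd, because $\psi$ is ramified there. The other zeros of $gh$ are split or ramified in $Y$. By weak approximation on $Y$, we can prescribe the valuations of $w$ at those points. After removing squares, we may therefore assume that
$$w=\mu\,h\,m,$$
where $\mu\in K^*$ and $m$ is monic, separable and prime to $gh$.

Write $g=\lambda g_0$ with $g_0$ monic, and put $C=\psi(\infty)=b_h+B$. Since $\psi$ is unramified at the zeros of $g$, at the zeros of $m$ and at infinity, we have:

1. $w$ is a square modulo $g$;
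2. $g$ is a square modulo $m$;
3. if $\deg w$ is odd, then $\lambda$ is a square, and consequently $C=0$.

Let $e=[1;hm]$. By (1), this is also $[1;g_0hm]$. Applying (2) twice, we get
$$[hm;g_0]+[g_0m;h]+[g_0h;m]=e.$$
By property 1, the first term is $\langle\mu\rangle[1;g_0]=0$. The second term is $\langle\lambda\rangle[\varepsilon m;h]$. By property 2, the third is $\langle\lambda\rangle[h;m]$. Finally, (1) and property 3 show that $\langle\lambda\rangle e=e$. It follows that
$$[\varepsilon m;h]+[h;m]=e=[m;h]+[h;m],$$
where the second equality is (2). Thus $\delta_h(m)=0$. By (4) and Lemma 1.2(a), this means that $\delta_h(1)=\langle\beta_h,m\rangle$.

By property 2, each zero of $m$ lifts to a point of $Y$ with the same residue field. So $\psi=\beta_h+C$ vanishes at these zeros, and $\langle\beta_h,m\rangle=(\deg m)C$. Property 3 gives $(\deg h+\deg m)C=0$. Therefore
$$\delta_h(1)=(\deg h)\,C.\tag{6}$$
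Since $\deg h+\deg h^*=7$ is odd, Lemma 1.2(a), (6) and (5) now yield
$$\langle\psi,h^*\rangle=\operatorname{Cor}_h(\varepsilon,h^*)+(\deg h)C+C=b_h+C=B.\qquad\square$$

**Proposition 2.2.** *Let $K$ be a completion of $k$ such that $X(K)\ne\emptyset$, and let $h$ be special. There is an admissible polynomial $m\in K[t]$ of odd degree with $\langle\alpha_h,m\rangle=0$.*

*Proof.* We may assume that $K\neq\mathbb C$. Let $D$ be the element of order $2$ in $\operatorname{Br}K$, and suppose that the proposition is false.

*Step 1.* By Lemma 1.3(b), the pairs
$$\big(\deg m \bmod 2,\ \operatorname{inv}\langle\alpha_h,m\rangle\big),\qquad m\text{ admissible},$$
form a subgroup of $\mathbb F_2^2$. It does not contain $(1,0)$, so some linear form vanishes on it and is nonzero at $(1,0)$. In other words, one of the classes $D$ and $\alpha_h+D$ pairs trivially with every admissible polynomial. Replacing $h$ by $1$ in the first case, we may assume that $\psi=\alpha_h+D$ does so.

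For every finite extension $K'/K$ and every $\tau\in K'$ with $f(\tau)\ne0$, we then have
$$\alpha(\tau)=0\ \Longrightarrow\ \psi(\tau)=0.\tag{7}$$
To see this, move $\tau$ slightly so that it generates $K'$. Its minimal polynomial is admissible, and corestriction is injective. The implication (7) also holds for $\psi+\alpha=\alpha_{h^*}+D$.

*Step 2.* Choose $g$ by Lemma 1.1 and let $Y$ be the curve $y^2=g(t)$, which has genus one. The classes $\alpha$ and $\psi$ define homomorphisms $\operatorname{Pic}Y\to\mathbb F_2$. By continuity, (7) holds at all points of $Y(K')$. We claim that
$$\ker\alpha\subset\ker\psi\quad\text{in }\operatorname{Pic}Y.\tag{8}$$

Assume first that $Y(K)\neq\emptyset$. By Riemann–Roch, $\operatorname{Pic}Y$ is generated by rational points. If $\alpha$ took the value $D$ at all of them, then $\alpha+D$ would be zero in $\operatorname{Br}Y$ by (A). Lemma 2.1, applied to the special divisor $f$, would then give $D=\langle\alpha+D,1\rangle=0$, which is absurd. So there is a point $Q_0\in Y(K)$ with $\alpha(Q_0)=0$, and hence $\psi(Q_0)=0$. Every divisor class has the form $Q+jQ_0$ with $Q\in Y(K)$ and $j\in\mathbb Z$. Applying (7) at $Q$ proves (8).

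Assume next that $Y(K)=\emptyset$. Let $H$ be the fibre of $Y\to\mathbb P^1$ over a point $\tau_0\in K$ with $f(\tau_0)\ne0$. The pairings of $\alpha$ and $\psi$ with $H$ are $2\alpha(\tau_0)=0$ and $2\psi(\tau_0)=0$. By Riemann–Roch, every divisor class has even degree and has the form $Q+jH$, where $Q$ is a closed point of degree $2$. If such a class lies in $\ker\alpha$, then $\alpha(Q)=0$, so $\psi(Q)=0$ by (7). This proves (8).

By (8) and (A), one of the classes $\psi$ and $\psi+\alpha$ is zero in $\operatorname{Br}Y$. Interchanging $h$ and $h^*$ if necessary, we may assume that $\psi=\alpha_h+D$ is zero in $\operatorname{Br}Y$ and satisfies (7).

*Step 3.* Let $\theta$ be a root of $h^*$ and put $K'=K(\theta)$. The class $\psi$ is unramified at $\theta$, and we show that $\psi(\theta)=0$.

If $\varepsilon(\theta)$ is a square in $K'$, then $\theta$ lifts to $Y(K')$ and the assertion is clear. Suppose that it is not a square. For $\tau\in K'$ close to $\theta$ and different from it, we have
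$$\alpha(\tau)=(\varepsilon(\theta),\tau-\theta)+c,$$
where $c\in\operatorname{Br}K'$ is killed by $2$ and independent of $\tau$. The Hilbert symbol takes both of its values in every neighbourhood of $\theta$. So there are points $\tau$ arbitrarily close to $\theta$ with $\alpha(\tau)=0$. Then $\psi(\theta)=0$ by (7) and continuity.

It follows that $\langle\psi,h^*\rangle=0$. But Lemma 2.1 gives $\langle\psi,h^*\rangle=D$, a contradiction. $\square$

**Remark 2.3.** The case $h=1$ shows that admissible polynomials of odd degree exist. The other cases say that the local value of $\beta_h$ can be made equal to that of the global class $b_h$. This is what will remove the Brauer–Manin obstruction.

We turn to the global argument. Let $f=f_1\cdots f_r$ be the factorization of $f$ into monic irreducible polynomials over $k$. Put $k_i=k_{f_i}$, and let $\theta_i$ and $\varepsilon_i$ be the images of $s$ and $\varepsilon$ in $k_i$.

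A finite set $S$ of places of $k$ will be called *large* if it contains the archimedean places and the places above $2$, and if the following conditions hold for each $v\notin S$:

- $f$ has coefficients in $\mathcal O_v$, and its discriminant is a unit;
- $\varepsilon$ is a unit of $\mathcal O_v[s]/(f)$;
- $b_h$ vanishes in $\operatorname{Br}k_v$ for every special $h$.

The next lemma is a form of Salberger's approximation lemma. We use strong approximation in place of Dirichlet's theorem, following an idea of Harpaz and Wittenberg [12].

**Lemma 2.4.** *Let $S$ be large and let $N\ge7$ be odd. For each $v\in S$, let $m_v\in k_v[t]$ be admissible of degree $N$. Assume that*
$$\sum_{v\in S}\operatorname{inv}_v\langle\beta_{f_i},m_v\rangle=0\qquad(1\le i\le r).\tag{9}$$
*Then there is an admissible polynomial $m\in k[t]$ of degree $N$.*

*Proof.* Choose a place $v_0\notin S$ which splits completely in all the fields $k_i(\sqrt{\varepsilon_i})$. Then $\alpha$ vanishes over $k_{v_0}(t)$. Put $S_0=S\cup\{v_0\}$.

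We first construct the specializations of $m$. Fix $i$. By Lemma 1.2(a), condition (9) says that the invariants of the symbols $(\varepsilon_i,-m_v(\theta_i))$, at the places $w$ of $k_i$ above $S$, add up to zero. By class field theory, there is $\rho\in k_i^*$ such that $(\varepsilon_i,\rho)$ has the same invariants at these places and is trivial at all others.

Let $\Sigma$ be the finite set of places of $k_i$, not above $S_0$, at which $\rho$ is not a unit. We can choose $x_w,y_w\in k_{i,w}$ with
$$\rho\,(x_w^2-\varepsilon_iy_w^2)=
\begin{cases}-m_v(\theta_i)&\text{if }w\mid v,\ v\in S,\\ 1&\text{if }w\in\Sigma.\end{cases}$$
By strong approximation away from $v_0$, choose $x\in k_i^*$ close to these $x_w$ and integral at all other places not above $v_0$. Then choose $y\in k_i$ in the same way, requiring also that $y$ be a unit at the finitely many of those other places where $x$ is not one. Put $\rho_i=\rho\,(x^2-\varepsilon_iy^2)$. This element has the following properties:

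- it is as close as we please to $-m_v(\theta_i)$, for each $v\in S$;
- it is integral at every place $w$ not above $S_0$;
- if it is not a unit at such a place $w$, then $\varepsilon_i$ is a square in $k_{i,w}$.

The last property holds because in that case $x$ and $y$ are units at $w$ and $x^2\equiv\varepsilon_iy^2\pmod w$.

Let $R\in k[t]$ be the polynomial of degree less than $7$ with $R(\theta_i)=-\rho_i$ for all $i$. It is integral outside $S_0$, since $\mathcal O_v[s]/(f)$ is a maximal order for $v\notin S$. For $v\in S$, write $m_v=fT_v+R_v$ with $\deg R_v<7$. Then $R$ is close to $R_v$. By strong approximation, choose a monic $T\in k[t]$ of degree $N-7$ which is close to every $T_v$ and integral outside $S_0$. Put
$$m=fT+R.$$
By Lemma 1.3(a), we may arrange that $m$ is admissible over $k_v$ for all $v\in S$. In particular, it is separable and prime to $f$.

Let $\tau$ be a root of $m$, put $k'=k(\tau)$, and let $u$ be a place of $k'$. If $u$ lies above $S_0$, then $\alpha(\tau)$ vanishes at $u$ by construction. Otherwise $\tau$ is integral at $u$ and $b_f$ vanishes there. The localization of $\alpha(\tau)$ at $u$ is then a sum of corestrictions of symbols $(\varepsilon_i,\tau-\theta_i)$, taken over the field factors of the algebras $k_i\otimes_kk'_u$.

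If $\tau-\theta_i$ is a unit in such a factor, the symbol is trivial. If it is not, then $-\rho_i=m(\theta_i)$ is congruent to $m(\tau)=0$ modulo the maximal ideal. So $\varepsilon_i$ is a square in that factor, and the symbol is again trivial. Thus $\alpha(\tau)$ vanishes at every place of $k'$, and $\alpha(\tau)=0$ by the Brauer–Hasse–Noether theorem. $\square$

We can now prove Theorem 0.3, in the following form.

**Theorem 2.5.** *Assume that $X(k_v)\ne\emptyset$ for all $v$. There are an extension $k'/k$ of odd degree and an element $\tau\in k'$ such that $q_\tau$ vanishes on a subspace of dimension $3$ defined over $k'$.*

*Proof.* Identify the monic divisors of $f$ with the vectors of $\mathbb F_2^r$, and put $n_i=N_{k_i/k}(\varepsilon_i)$. The special divisors form the kernel $G$ of the homomorphism
$$\mathbb F_2^r\to k^*/k^{*2},\qquad (e_i)\mapsto\prod_i n_i^{e_i}.$$
Fix a large set $S$. For $v\in S$, let $A_v\subset\mathbb F_2^r$ be the set of vectors
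$$\big(\operatorname{inv}_v\langle\beta_{f_i},m_v\rangle\big)_{i},$$
where $m_v\in k_v[t]$ is admissible of odd degree. This set is nonempty by Proposition 2.2, and it is closed under sums of three elements by Lemma 1.3(b). It is therefore an affine subspace, and so is $A=\sum_{v\in S}A_v$.

Let $h\in G$. By Proposition 2.2 and (5), we can choose the $m_v$ so that $\langle\beta_h,m_v\rangle=b_h$ in $\operatorname{Br}k_v$ for every $v\in S$. The resulting vector $a\in A$ satisfies
$$h\cdot a=\sum_{v\in S}\operatorname{inv}_vb_h=0$$
by global reciprocity. So no element of $G$ is identically $1$ on $A$. Since $A$ is an affine subspace, its image in $\operatorname{Hom}(G,\mathbb F_2)$ contains zero. Hence there is a single choice of the $m_v$ whose vector $a=(a_i)$ is orthogonal to all of $G$. By Lemma 1.3(c), we may assume that these $m_v$ have a common odd degree $N\ge7$.

As $a$ is orthogonal to $G$, the rule $n_i\mapsto a_i$ defines a character of the subgroup of $k^*/k^{*2}$ generated by the $n_i$. By Chebotarev's theorem, there is a place $v_1\notin S$ such that, for each $i$, the unit $n_i$ is a square at $v_1$ if and only if $a_i=0$.

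Let $m_{v_1}$ be a monic polynomial with $N$ distinct roots in $k_{v_1}$, all of valuation $-1$. For each such root $\tau$, the element $1-s/\tau$ is a square in $k_f\otimes_k k_{v_1}$. Thus $\beta_{f_i}(\tau)=(n_i,\tau)$ has invariant $a_i$, and $\alpha(\tau)=(N_f(\varepsilon),\tau)=0$. So $m_{v_1}$ is admissible and, because $N$ is odd, its vector is $a$.

Condition (9) now holds for the large set $S\cup\{v_1\}$, and Lemma 2.4 gives an admissible $m\in k[t]$ of odd degree. Let $\tau$ be a root of an irreducible factor of $m$ of odd degree, and put $k'=k(\tau)$. Then $\alpha(\tau)=0$. The form $q_\tau$ is isotropic over every completion of $k'$, since it vanishes on $X$. It is therefore isotropic over $k'$ by the Hasse–Minkowski theorem, and Lemma 1.2(c) applies. $\square$

*Proof of Theorem 0.1.* By Theorem 2.5, there are an extension $k'/k$ of odd degree and a plane $\Pi\subset\mathbb P^6_{k'}$ on which some $q_\tau$ vanishes. The intersection $X_{k'}\cap\Pi$ is the zero locus of $q_\infty$ in $\Pi$.

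If the restriction of $q_\infty$ to $\Pi$ is degenerate, a nonzero vector in its radical gives a point of $X(k')$. Otherwise $X_{k'}$ contains a smooth conic. It also has points in all completions of $k'$, so $X(k')\ne\emptyset$ by (B). In either case, (C) gives $X(k)\ne\emptyset$. $\square$

*Proof of Corollary 0.2.* The Hasse principle is Theorem 0.1 for $n=6$, is proved in [13] for $n=7$, and is proved in [6] for $n\ge8$. For $n\ge6$, a smooth complete intersection of two quadrics which has a rational point satisfies weak approximation [6]. $\square$

## References

[1] J. Kr. Arason, *Cohomologische Invarianten quadratischer Formen*, J. Algebra 36 (1975).

[2] B. J. Birch and H. P. F. Swinnerton-Dyer, *The Hasse problem for rational surfaces*, J. reine angew. Math. 274/275 (1975).

[3] A. Brumer, *Remarques sur les couples de formes quadratiques*, C. R. Acad. Sci. Paris 286 (1978); M. Amer, *Quadratische Formen über Funktionenkörpern*, Dissertation, Mainz, 1976.

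[4] J.-L. Colliot-Thélène, *Principe local-global pour les zéro-cycles sur les surfaces réglées*, J. Amer. Math. Soc. 13 (2000).

[5] J.-L. Colliot-Thélène, *Retour sur l'arithmétique des intersections de deux quadriques*, with an appendix by A. Kuznetsov, J. reine angew. Math. 806 (2024).

[6] J.-L. Colliot-Thélène, J.-J. Sansuc and H. P. F. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces I, II*, J. reine angew. Math. 373, 374 (1987).

[7] B. Creutz and B. Viray, *Two torsion in the Brauer group of a hyperelliptic curve*, Manuscripta Math. 147 (2015).

[8] B. Creutz and B. Viray, *Quadratic points on intersections of two quadrics*, Algebra Number Theory 17 (2023).

[9] E. Frossard, *Obstruction de Brauer–Manin pour les zéro-cycles sur des fibrations en variétés de Severi–Brauer*, J. reine angew. Math. 557 (2003).

[10] C. D. González-Avilés, *On the Hasse principle for zero-cycles on Severi–Brauer fibrations*, arXiv preprint, May 2005.

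[11] D. Harari, *Méthode des fibrations et obstruction de Manin*, Duke Math. J. 75 (1994).

[12] Y. Harpaz and O. Wittenberg, *On the fibration method for zero-cycles and rational points*, Ann. of Math. 183 (2016).

[13] D. R. Heath-Brown, *Zeros of pairs of quadratic forms*, J. reine angew. Math. 739 (2018).

[14] W. Kim and K. Yeon, *On systems of quadratic forms in many variables*, arXiv:2611.40098.

[15] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

[16] S. Lichtenbaum, *Duality theorems for curves over $p$-adic fields*, Invent. Math. 7 (1969).

[17] P. Salberger, *Zero-cycles on rational surfaces over number fields*, Invent. Math. 91 (1988).

[18] E. Witt, *Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefkörper über reellem Funktionenkörper*, J. reine angew. Math. 171 (1934).

[19] O. Wittenberg, *Intersections de deux quadriques et pinceaux de courbes de genre 1*, Lecture Notes in Math. 1901, Springer, 2007.
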